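\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\sd}{\sigma_{\rm d}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Prescribed accumulation sets of eigenvalues]{Schr\"odinger operators with prescribed accumulation sets of complex eigenvalues}
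\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the sets of non-zero accumulation points of the eigenvalues of $-\Delta+V$ in $L^2(\R^d)$ for complex $V$. Every relatively closed subset of $(0,\infty)$ occurs for a small $V\in L^p$ if $p>\frac{d+1}2$. It also occurs under any decay condition $|V(x)|\le w(|x|)$ with monotone non-integrable $w$, and this is optimal. For $d\ge2$ and $p\le\frac{d+1}2$, a compact subset of $(0,\infty)$ occurs if and only if it is a Carleson set. Every such set is realised by a Schwartz potential, in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Pavlov \cite{Pav} discovered that the eigenvalues of a non-selfadjoint Schr\"odinger operator on the half-line can accumulate at a positive energy even if the potential decays rapidly. For $H_V:=-\Delta+V$ in $L^2(\R^d)$, B\"ogli \cite[Theorem~1]{B} constructed arbitrarily small complex potentials in $L^p\cap L^\infty$, $p>d$, whose eigenvalues accumulate at every point of $[0,\infty)$. B\"ogli and Cuenin \cite[Theorem~5]{BC} extended this to $p>\frac{d+1}2$, which is best possible by Frank's bound \cite{F}. These constructions give no rate of pointwise decay. Cuenin \cite{Cu} obtained, for $p>d$, a version with $V=\mathcal O(|x|^{-\beta})$ for some $\beta>0$.

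Two questions remain. How fast can such a potential decay? And which sets other than $[0,\infty)$ are possible, in particular for $p\le\frac{d+1}2$? For Jacobi matrices, the problem of describing the possible sets was raised by Egorova and Golinskii \cite{EG}. We answer the first question, and the second one away from the energy~$0$.

Let $\sd(H_V):=\sigma(H_V)\setminus[0,\infty)$, and let $\cA(V)$ be the set of accumulation points of $\sd(H_V)$ in $(0,\infty)$. The first theorem concerns long-range potentials.

\begin{theorem}\label{thmlong}
Let $d\in\N$ and $\cE>0$, and let $E$ be relatively closed in $(0,\infty)$. Let $w:[0,\infty)\to(0,\infty)$ be non-increasing with $\int_0^\infty w(r)\,\rd r=\infty$. Then there is a potential $V$, decaying at infinity, such that
$$|V(x)|\le\min\{w(|x|),\cE\},\qquad \cA(V)=E.$$
If $\liminf_{r\to\infty}rw(r)>0$ and $p>\frac{d+1}2$, one can achieve in addition that $\|V\|_p\le\cE$ and that $V\in L^s(\R^d)$ for all $s>\frac{d+1}2$.
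\end{theorem}

For instance, accumulation at every point of $[0,\infty)$ is compatible with the decay $V=\mathcal O(1/(|x|\log|x|))$. Short-range potentials, on the other hand, obey a restriction that persists at the endpoint $p=\frac{d+1}2$.

\begin{theorem}\label{thmshort}
Assume one of the following:
\begin{enumerate}
\item[\rm(a)] $d\ge2$ and $V\in L^p(\R^d)$, where $\frac d2\le p\le\frac{d+1}2$ and $p>1$;
\item[\rm(b)] $d\in\N$ and $|V(x)|\le C(1+|x|)^{-\tau}$, where $\tau>1$.
\end{enumerate}
Then $Z=\sd(H_V)$ is bounded and, for every compact interval $I\subset(0,\infty)$,
\begin{equation}\label{BC}
\sum_{z\in Z,\ \re z\in I}|\im z|<\infty,\qquad \int_I\log_+\frac1{\dist(t,Z)}\,\rd t<\infty.
\end{equation}
\end{theorem}

The third theorem is a converse, even for much better potentials.

\begin{theorem}\label{thmschwartz}
Let $d\in\N$ and $\cE>0$. Let $Z$ be a bounded subset of the open upper half-plane which satisfies \eqref{BC} for all such $I$ and whose accumulation points lie in $(0,\infty)$. Then there is a radial Schwartz function $V$ with $\|V\|_\infty\le\cE$ such that, outside any neighbourhood of $0$, the sets $\sd(H_V)$ and $Z$ differ by finitely many points.
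\end{theorem}

A compact set $E\subset\R$ is a \emph{Carleson set} \cite{Ca} if $\log_+(1/\dist(\cdot,E))$ is integrable. Equivalently, $E$ has measure zero and its bounded complementary intervals $I_j$ satisfy $\sum_j|I_j|\log(1/|I_j|)<\infty$.

\begin{corollary}\label{cor}
Let $E\subset(0,\infty)$ be compact.
\begin{enumerate}
\item[\rm i)] Let $d\ge2$, $p\ge\frac d2$, $p>1$. Then $E=\cA(V)$ for some $V\in L^p(\R^d)$ if and only if $p>\frac{d+1}2$ or $E$ is a Carleson set.
\item[\rm ii)] Let $d\in\N$, $\tau>0$. Then $E=\cA(V)$ for some bounded $V=\mathcal O(|x|^{-\tau})$ if and only if $\tau\le1$ or $E$ is a Carleson set.
\end{enumerate}
Moreover, for positive non-increasing $w$, a decaying $V$ with $|V(x)|\le w(|x|)$ and $\cA(V)=(0,\infty)$ exists if and only if $w$ is not integrable.
\end{corollary}

\begin{proof}
The long-range cases follow from Theorem~\ref{thmlong}. In the other cases the Carleson condition is necessary by Theorem~\ref{thmshort}, because $\dist(t,\sd(H_V))\le\dist(t,\cA(V))$. For sufficiency apply Theorem~\ref{thmschwartz} to $Z=\{t_n+\I2^{-n}\}$, where $t_n\in E$ and each point of $E$ is the limit of a subsequence of $(t_n)$. The last claim follows from Theorem~\ref{thmlong} and Lemma~\ref{lemenv} below.
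\end{proof}

The results also bear on Lieb--Thirring inequalities. By Theorem~\ref{thmschwartz}, in every dimension there is a Schwartz potential with $\sum_{z\in\sd(H_V)}|z|^\gamma=\infty$ for all $\gamma\ge0$. Under assumption (a), the first condition in \eqref{BC} is due to Frank and Sabin \cite{FS}, and Theorem~\ref{thmschwartz} shows that the power of $|\im z|$ cannot be lowered. Restrictions of Carleson type go back to Pavlov's work on rapidly decaying potentials; see also \cite{EG}. Case (b) combines this idea with the classical limiting absorption principle. The new part of Theorem~\ref{thmshort} is the second condition under assumption (a).

Sections~\ref{seclong}, \ref{secshort} and \ref{secschwartz} contain the proofs of Theorems~\ref{thmlong}, \ref{thmshort} and \ref{thmschwartz}. Their main ingredients are as follows.
\begin{enumerate}
\item[\rm(I)] We add one eigenvalue at a time, as in \cite{B}. A potential of Wigner--von Neumann type \cite{WvN} produces a quasimode at one energy and is harmless at the others. Complex symmetry then turns the quasimode into an eigenfunction. For the $L^p$ bound we use the Knapp scaling of \cite{BC}.
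\item[\rm(II)] Off-diagonal resolvent estimates show that the eigenvalues are locally the zeros of a H\"older continuous analytic function, even for $p=\frac{d+1}2$.
\item[\rm(III)] A Marchenko equation and a fixed point argument produce a radial Jost function with prescribed zeros. A generic perturbation prevents accumulation for the other angular momenta.
\end{enumerate}

We do not control whether $0$ is an accumulation point, and in the short-range case we do not classify the sets $\cA(V)$ that reach down to $0$. We also leave open the classification for $L^1(\R)$.

Our notation is as follows. For $V\in L^p$ as above, $H_V$ is the $m$-sectorial form sum. For all potentials considered, $\sd(H_V)$ consists of isolated eigenvalues of finite multiplicity \cite{F3}. We write $R_V(z):=(H_V-z)^{-1}$, $r=|x|$, $\omega=x/r$, $\jx=(1+r^2)^{1/2}$ and $\K:=\{k\in\C\setminus\{0\}:\im k\ge0\}$. The Wronskian is $[f,g]:=fg'-f'g$. With $\nu:=\frac d2-1$ and $q(r):=(\nu^2-\frac14)r^{-2}$, the free radial equation
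\begin{equation}\label{free}
-y''+qy=k^2y,\qquad \re k>0,
\end{equation}
has the Hankel solutions $h_\pm(r,k)=\e^{\pm\I kr}(1+\mathcal O(r^{-1}))$, with $[h_-,h_+]=2\I k$. They are holomorphic in $k$, and the asymptotics are locally uniform in $k$ and may be differentiated \cite[Section~9.2]{AS}.

Let $\Omega_0:=\{r<2\}$ and $\Omega_j:=\{2^j\le r<2^{j+1}\}$, $j\in\N$, and define
$$\|F\|_{\cB}:=\sum_j2^{j/2}\|F\|_{L^2(\Omega_j)},\qquad \|u\|_{\cB^*}:=\sup_j2^{-j/2}\|u\|_{L^2(\Omega_j)}.$$
The Agmon--H\"ormander estimate \cite{AH}, together with scaling, gives
\begin{equation}\label{AH}
|k|\,\|R_0(k^2)F\|_{\cB^*}+\|\nabla R_0(k^2)F\|_{\cB^*}\le C_\delta\|F\|_{\cB},\qquad \im k>0,\ |k|\ge\delta>0.
\end{equation}

\section{Schr\"odinger operator with long-range potential}\label{seclong}

Let $V$ be bounded with compact support, and let $\chi$ be the characteristic function of a ball containing $\supp V$. The operator $\chi R_0(k^2)\chi$ continues holomorphically from $\im k>0$ across $\R\setminus\{0\}$, with values in every Schatten class of order $n>\frac d2$. We call $k\in\K$ \emph{regular for $V$} if $1+VR_0(k^2)\chi$ is invertible in $L^2$. This does not depend on $\chi$, and for $\im k>0$ it means $k^2\notin\sigma(H_V)$. Regularity is stable under small changes of $k$ and of the coupling constant.

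The first lemma is a variant, for a non-selfadjoint background, of the construction in \cite[Sections~2, 3]{BC}. It uses the antilinear eigenvalue problem for complex symmetric operators; see \cite{PGP}.

\begin{lemma}\label{lemtakagi}
Let $V$ and $\rho\ge0$ be bounded with compact support, and let $z\notin\R$. Assume that $u\in W^{2,2}(\R^d)$ satisfies
$$(H_V-z)u=\rho^{1/2}f,\qquad \|f\|\le\eta\|\rho^{1/2}u\|,\qquad \rho^{1/2}u\ne0.$$
Then $z$ is an eigenvalue of $H_{V+U}$ for some $U$ with $|U|\le\eta\rho$.
\end{lemma}

\begin{proof}
We may assume $z\notin\sigma(H_V)$. The operator $K:=\rho^{1/2}R_V(z)\rho^{1/2}$ is compact, and $s:=\|K\|\ge1/\eta$. Since $H_V^*=H_{\overline V}$, the antilinear map $Tv:=\overline{Kv}$ satisfies $T^2=K^*K$. Take $v\ne0$ with $T^2v=s^2v$. Put $g:=Tv+sv$ if this is non-zero, and $g:=\I v$ otherwise. In both cases $Kg=s\overline g$.

Let $\psi:=R_V(z)\rho^{1/2}g$, so that $\rho^{1/2}\psi=s\overline g\ne0$. Define $U:=-s^{-1}\rho g/\overline g$ where $g\neq0$, and $U:=0$ elsewhere. Then $U\psi=-\rho^{1/2}g=-(H_V-z)\psi$.
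\end{proof}

Our perturbations will be dominated by weights of the form
\begin{equation}\label{weight}
b:=\sum_{j=j_0}^{j_1}c_j2^{-j}\chi_{\Omega_j},\qquad 0<c_j\le c<1,\qquad \sum_{j=j_0}^{j_1}c_j\le2M,\qquad L:=2^{j_0}\ge\frac1c,
\end{equation}
where $M\ge1$. Note that $b\le2c/r$ and $b\le c/L$. Multiplication by $b^{1/2}$ has norm at most $(2M)^{1/2}$ from $L^2$ to $\cB$ and from $\cB^*$ to $L^2$. The next lemma expresses that a radial oscillation of frequency $2\kappa$ is resonant only at the energy $\kappa^2$.

\begin{lemma}\label{lemnonres}
Let $V$ be bounded with compact support, let $\cK\subset\K$ be compact and regular for $V$, and let $\kappa>0$ with $\pm\kappa\notin\cK$. There is $C_0=C_0(V,\cK,\kappa)$ with the following property. If $b$ is as in \eqref{weight} with $\supp V\subset\{r<L\}$, and $\alpha\in C_0^\infty(\R^d)$ satisfies $|\alpha|\le b$ and $|\nabla\alpha|\le cb$, then for $z=k^2$ with $k\in\cK$, $\im k>0$,
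$$\|b^{1/2}R_V(z)b^{1/2}\|\le C_0M,\qquad \|b^{1/2}R_V(z)\,\alpha\sin(2\kappa r)\,R_V(z)b^{1/2}\|\le C_0cM^2.$$
\end{lemma}

\begin{proof}
Let $\|f\|=1$ and $u:=R_V(z)b^{1/2}f$. Then $u=R_0(z)F$, where
$$F:=b^{1/2}f-Vu,\qquad Vu=(1+VR_0(z)\chi)^{-1}VR_0(z)b^{1/2}f.$$
Regularity and \eqref{AH} give $\|F\|_{\cB}+\|u\|_{\cB^*}+\|\nabla u\|_{\cB^*}\le CM^{1/2}$. Hence
\begin{equation}\label{ub}
\|b^{1/2}u\|+\|b^{1/2}\nabla u\|\le CM,
\end{equation}
which proves the first claim.

Next we bound $\nabla^\perp u:=\nabla u-\omega\partial_ru$ by a Morawetz argument, as in \cite{PV}. For $Nu:=\nabla\jx\cdot\nabla u+\frac12(\Delta\jx)u$, integration by parts yields
$$\re\langle zu+F,Nu\rangle=\re\langle-\Delta u,Nu\rangle=\int D^2\jx(\nabla u,\nabla\overline u)-\frac14\int(\Delta^2\jx)|u|^2 .$$
The Hessian term dominates $\int\jx^{-1}|\nabla^\perp u|^2$. The last integral and $\langle F,Nu\rangle$ are $\mathcal O(M)$, as $\Delta^2\jx=\mathcal O(\jx^{-3})$. Since $\langle u,Nu\rangle$ is purely imaginary,
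$$|\re\langle zu,Nu\rangle|\le C|\im z|\big(\|u\|^2+\|\nabla u\|^2\big)\le C|\langle F,u\rangle|\le CM;$$
here we used $\|\nabla u\|^2-z\|u\|^2=\langle F,u\rangle$. In view of $b\le2c/r$, we obtain
\begin{equation}\label{tang}
\|b^{1/2}\nabla^\perp u\|^2\le CcM.
\end{equation}

Let $v,\widetilde F$ be defined like $u,F$ from a second unit vector, and put $\Phi:=\alpha\e^{\pm2\I\kappa r}$. Since $R_V(z)$ equals its transpose, it suffices to show that $P_0:=\int\Phi uv$ is $\mathcal O(cM^2)$. We write $\approx$ for equality up to $\mathcal O(cM^2)$. By \eqref{tang},
$$P_1:=\int\Phi\,\nabla u\cdot\nabla v\approx\int\Phi\,\partial_ru\,\partial_rv.$$
We have $\nabla\Phi=\pm2\I\kappa\Phi\omega+\mathcal O(cb)$ and $\Phi\nabla\omega=\mathcal O(cb)$. Moreover, $|\Phi F|\le cb^{1/2}|f|$, and similarly for $\widetilde F$. By \eqref{ub}, the $\mathcal O(cb)$ terms and the terms containing $F$ or $\widetilde F$ are therefore negligible below.

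Multiply the identity $\Delta(uv)=2\nabla u\cdot\nabla v-2zuv-Fv-\widetilde Fu$ by $\Phi$ and integrate. This gives
$$2P_1-2zP_0\approx-\int\nabla\Phi\cdot\nabla(uv)\approx\mp2\I\kappa\int\Phi\,\omega\cdot\nabla(uv)\approx-4\kappa^2P_0.$$
Testing the identity
$$\operatorname{div}\big(\nabla u\otimes\nabla v+\nabla v\otimes\nabla u\big)-\nabla\big(\nabla u\cdot\nabla v-zuv\big)=-F\nabla v-\widetilde F\nabla u$$
against the vector field $\Phi\omega$ gives
$$0\approx2\int\Phi\,\partial_ru\,\partial_rv-P_1+zP_0\approx P_1+zP_0.$$
Eliminating $P_1$, we arrive at $(z-\kappa^2)P_0\approx0$. As $|z-\kappa^2|$ is bounded below on $\cK$, the second claim follows.
\end{proof}

We can now create an eigenvalue while keeping a given set free of spectrum.

\begin{lemma}\label{lemstep}
Let $V,\cK,\kappa$ be as in Lemma~{\rm\ref{lemnonres}}, let $w$ be as in Theorem~{\rm\ref{thmlong}}, and let $\eps>0$. There is $U$ with compact support disjoint from $\supp V$ and with $|U|\le\min\{w(r),\eps\}$ such that $\cK$ is regular for $V+U$, and $H_{V+U}$ has an eigenvalue in $\kappa^2+\I(0,\eps)$. If $\liminf_{r\to\infty}rw(r)>0$ and $p>\frac{d+1}2$, one can also achieve $\|U\|_p\le\eps$.
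\end{lemma}

\begin{proof}
Replacing $\cK$ by $\cK+\I[0,\delta]$ with small $\delta$, we may assume that its non-real points are dense in it. We shall choose $M\ge20$ large, then $c$ small, and then $L=2^{j_0}$ large. Constants $C$ do not depend on these parameters.

Put $c_j:=\min\{c,2^jw(2^{j+1})\}$. By Cauchy's condensation test, $\sum_jc_j=\infty$. Let $j_1$ be minimal with $\sum_{j_0}^{j_1}c_j\ge M$, and define $b$ by \eqref{weight}. Then $b\le w(r)$. Fix $a_0\in C_0^\infty(1,2)$ with $0\le a_0\le1$ and $\int a_0=\frac12$, and set
$$a(r):=\sum_{j=j_0}^{j_1}c_j2^{-j}a_0(2^{-j}r),\qquad \phi:=\re h_+(\cdot,\kappa),\qquad g(r):=\int_0^ra\phi^2 .$$
Then $0\le a\le b$ and $|a'|\le Cb/L$. Since $\phi=\cos(\kappa r)+\mathcal O(r^{-1})$, we have $g(\infty)=\frac12\int a+\mathcal O(M/L)\ge2m$ for large $L$, where $m:=M/10$. Choose $\xi\in C_0^\infty(0,2m)$ with $\xi=1$ on $[1,2m-1]$ and $|\xi'|\le2$, and define
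$$\Theta(s):=\xi(s)\cosh(s-m)^{-\frac1{4\kappa}},\qquad \vartheta(s):=-\frac1{4\kappa}\tanh(s-m).$$
In $L^2(\R)$ these functions satisfy
\begin{equation}\label{theta}
\|\Theta\|\ge1/C,\qquad \|\Theta'-\vartheta\Theta\|\le C\e^{-m/(4\kappa)}.
\end{equation}

We also need functions $\beta,\widetilde\beta$ on the unit sphere, with $\|\beta\|_{L^2}=1$. For the first assertion, and if $d=1$, let $\beta$ be constant and $\widetilde\beta=1$. For the $L^p$ assertion we take $c$ so small that $c_j=c$ for all large $j$; then $b\ge c/r$ where $b\neq0$, and $j_1-j_0\le M/c$. In this case, if $d\ge2$, let $\beta,\widetilde\beta$ be bump functions on a cap of radius $\theta:=L^{-1/2}\log L$ with
$$0\le\widetilde\beta\le1,\qquad \widetilde\beta=1\text{ on }\supp\beta,\qquad |\nabla\widetilde\beta|\le C\theta^{-1},\qquad \|\Delta_\omega\beta\|_{L^2}\le C\theta^{-2}.$$
Now define $\rho:=b\,\chi_{\supp\widetilde\beta}(\omega)$ and
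$$y:=\phi\,\Theta(g),\qquad u:=r^{-\frac{d-1}2}y\beta,\qquad \alpha:=-2\kappa a\,\vartheta(g)\widetilde\beta,\qquad U_1:=\alpha\sin(2\kappa r).$$
We have $|\alpha|\le\rho/2$ and $|\nabla\alpha|\le CL^{-1/2}b\le cb$ for large $L$. The function $u\in C_0^\infty(\R^d)$ is supported in $\{\rho>0\}$, away from $\supp V$. Using $4\phi\phi'=-2\kappa\sin(2\kappa r)+\mathcal O(r^{-1})$, we compute
\begin{align*}
-y''+(q-\kappa^2)y&=-(4a\phi^2\phi'+a'\phi^3)\Theta'(g)-a^2\phi^5\Theta''(g)\\
&=2\kappa a\sin(2\kappa r)\,\phi\,\Theta'(g)+\mathcal O_M(b/L).
\end{align*}
Consequently,
$$r^{\frac{d-1}2}(H_{V+U_1}-\kappa^2)u=\Big(2\kappa a\sin(2\kappa r)\,\phi\,(\Theta'-\vartheta\Theta)(g)+\mathcal O_M(b/L)\Big)\beta-\frac y{r^2}\Delta_\omega\beta.$$
The last term is present only if $\beta$ is non-constant, and then $r^{-2}\le b/(cL)$ on $\supp y$. The substitution $s=g(r)$, the bound $a\le b$ and \eqref{theta} yield
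$$\|\rho^{1/2}u\|\ge\frac1C,\qquad \|\rho^{-1/2}(H_{V+U_1}-\kappa^2)u\|\le C\e^{-m/(4\kappa)}+\mathcal O_{M,c}\big((\log L)^{-2}\big).$$
Take $L$ large, and then $z_0\in\kappa^2+\I(0,\eps)$ close to $\kappa^2$. Lemma~\ref{lemtakagi} applies with $\eta=C\e^{-m/(4\kappa)}$. It gives $U_2$ with $|U_2|\le\eta\rho$ such that $z_0$ is an eigenvalue of $H_{V+U}$, where $U:=U_1+U_2$.

We fix $M$ such that $\eta\le\frac12$ and $\eta(C_0M)^2\le\frac14$, and then $c$ such that $C_0cM^2\le\frac14$. Then $|U|\le\rho\le\min\{w(r),1/L\}$. In the $L^p$ case $\supp\rho$ has measure $\mathcal O_{M,c}(\theta^{d-1}L^d)$, so that
$$\|U\|_p^p=\mathcal O_{M,c}\big(L^{\frac{d+1}2-p}(\log L)^{d-1}\big)\longrightarrow0,\qquad L\to\infty.$$

It remains to check regularity. Write $U=\gamma b$ with $|\gamma|\le1$, and $K:=b^{1/2}R_V(k^2)b^{1/2}$. Lemma~\ref{lemnonres} gives
$$\|(\gamma K)^2\|\le\|K\gamma K\|\le C_0cM^2+\eta(C_0M)^2\le\tfrac12$$
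for non-real $k\in\cK$. For any large ball, $\chi R_V\chi=\chi R_0\chi(1+VR_0\chi)^{-1}$ is continuous on $\cK$, so the bound holds on all of $\cK$. Thus $1+\gamma K$ is invertible, and so is $1+UR_V\chi$. The factorisation $1+(V+U)R_0\chi=(1+UR_V\chi)(1+VR_0\chi)$ completes the proof.
\end{proof}

The following observation removes real zeros. We use it again in Section~\ref{secschwartz}.

\begin{lemma}\label{lemgeneric}
Let $I\subset\R$ be open and $D\subset\C$ a domain. Let $F\in C^1(I\times D)$ be holomorphic in the second variable, with $F(k,\cdot)\not\equiv0$ for each $k\in I$. Then $F(\cdot,t)$ has no zeros for almost every $t\in D$.
\end{lemma}

\begin{proof}
At each zero of $F$ there is $n\ge0$ with $\partial_t^nF=0\ne\partial_t^{n+1}F$. By Cauchy's formula $\partial_t^nF$ is $C^1$. The implicit function theorem shows that the zeros of $F$ lie on countably many $C^1$ graphs $t=t(k)$. Their projections to $\C$ have area zero.
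\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thmlong}}]
We may assume $E\ne\emptyset$. Choose $\lm_n\in E$ such that every point of $E$ is the limit of a subsequence. Choose compact sets $X_1\subset X_2\subset\dots$ in $\{k\in\R\setminus\{0\}:k^2\notin E\}$ whose interiors exhaust this open set. For the $L^p$ assertion let $p=p_1>p_2>\dots$ tend to $\frac{d+1}2$; otherwise let $p_n:=\infty$.

Starting from $V_0:=0$ and $\cK_0:=\emptyset$, we construct compactly supported potentials $V_n$, sets $\cK_n:=\cK_{n-1}\cup(X_n+\I[0,\delta_n])$ with $\delta_n>0$, and open discs $D_n$ such that:
\begin{enumerate}
\item[\rm i)] $|V_n|\le w(r)$, and $\|V_n-V_{n-1}\|_s\le2^{-n}\cE$ for $p_n\le s\le\infty$;
\item[\rm ii)] $\overline{D_n}\subset\{z:\im z>0,\ |z-\lm_n|<\frac1n\}$, and each of $D_1,\dots,D_n$ contains an eigenvalue of $H_{V_n}$;
\item[\rm iii)] $\cK_n$ is regular for $V_n$.
\end{enumerate}
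Apply Lemma~\ref{lemstep} to $V_{n-1}$, $\cK_{n-1}$, $\kappa=\sqrt{\lm_n}$ and $p_n$. Isolated eigenvalues are stable under perturbations of small norm \cite[Theorem~IV.3.16]{Kato}. So, for small $\eps$, the potential $\widetilde V:=V_{n-1}+U$ satisfies i), with strict norm inequalities, and ii), with a suitable $D_n$. Moreover, $\cK_{n-1}$ is regular for $\widetilde V$. All this remains true for $t\widetilde V$ if $|t|<1$ and $t$ is close to $1$.

The regularised determinant $\det_{d+1}(1+t\widetilde VR_0(k^2)\chi)$ equals $1$ at $t=0$. By Lemma~\ref{lemgeneric} we can therefore choose such a $t$ for which all of $\R\setminus\{0\}$ is regular for $V_n:=t\widetilde V$. Then iii) holds for small $\delta_n$.

By i), the $V_n$ converge uniformly to a potential $V$ with the required bounds. If $\overline{D_n}$ did not meet $\sigma(H_V)$, it would not meet $\sigma(H_{V_m})$ for large $m$, contrary to ii). Hence $E\subset\cA(V)$. If $H_V$ had an eigenvalue $k^2$ with $k$ in the interior of $\cK_n$, then so would $H_{V_m}$ for large $m$, contrary to iii). For $\lm\in(0,\infty)\setminus E$, both points $\pm\sqrt\lm$ are interior to some $X_n$, and thus $\lm\notin\cA(V)$.
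\end{proof}

\begin{rem}
For $E=(0,\infty)$ the sets $\cK_n$ are empty, and neither Lemma~\ref{lemnonres} nor Lemma~\ref{lemgeneric} is needed. In the $L^p$ case the quasimode can be placed inside a half-space, and Lemma~\ref{lemtakagi} holds there for real Robin boundary conditions. Hence the half-space result \cite[Theorem~2]{B} extends to $p>\frac{d+1}2$, with the additional bound $|V(x)|\le\cE/(1+|x|)$.
\end{rem}

\section{Schr\"odinger operator with short-range potential}\label{secshort}

Since $H_V^*=H_{\overline V}$, it is enough to study accumulation from the upper half-plane. We begin with a standard reduction to a scalar function.

\begin{lemma}\label{lemzeros}
Let $D$ be an open upper half-disc centred at $\lm\in\R$. Let $S(z)$ be compact operators, holomorphic in $D$ and norm continuous on $\overline D$. Assume that the set $Z$ of those $z\in D$ for which $1+S(z)$ is not invertible is countable. Then, in a neighbourhood of $\lm$, the sum of $\im z$ over $Z$ is finite and the accumulation points of $Z$ form a null subset of $\R$. If $S$ is H\"older continuous, then $\log_+(1/\dist(\cdot,Z))$ is integrable near $\lm$.
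\end{lemma}

\begin{proof}
After shrinking $D$, there is $S_0$ of finite rank with $\|S(z)-S_0\|\le\frac12$ on $\overline D$. Then $Z$ is the zero set in $D$ of
$$f(z):=\det\big(1+S_0(1+S(z)-S_0)^{-1}\big).$$
This function is holomorphic in $D$, continuous on $\overline D$ and not identically zero. A conformal map from $D$ onto the unit disc extends conformally across $\lm$. So Jensen's formula shows that, near $\lm$, the zeros satisfy the Blaschke condition and $\log|f|$ is integrable on $\R$. In particular $f\ne0$ almost everywhere there. If $S$ is H\"older continuous, then so is $f$, and $|f(t)|\le C\dist(t,Z)^\alpha$ for some $\alpha>0$.
\end{proof}

\begin{lemma}\label{lemenv}
Let $w:[0,\infty)\to(0,\infty)$ be non-increasing and integrable, and let $|V|\le w(r)$. Then $S(k^2):=w^{-1/2}VR_0(k^2)w^{1/2}$ is compact and extends norm continuously to $k\in\K$. The set $\sd(H_V)$ is bounded, and $\cA(V)$ has measure zero.
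\end{lemma}

\begin{proof}
We have $\sum_j2^j\sup_{\Omega_j}w<\infty$. So multiplication by $w^{1/2}$, from $L^2$ to $\cB$ and from $\cB^*$ to $L^2$, is the norm limit of its compactly supported truncations. Together with \eqref{AH}, this gives compactness, continuity and $\|S(k^2)\|=\mathcal O(|k|^{-1})$ as $|k|\to\infty$. Now apply the Birman--Schwinger principle and Lemma~\ref{lemzeros}.
\end{proof}

For $d\ge2$ we use the uniform Sobolev inequalities of Kenig--Ruiz--Sogge \cite{KRS}, Guti\'errez \cite{G} and Ev\'equoz \cite{Ev}; see \cite{KL} for a unified account. They state that
\begin{equation}\label{sobolev}
\|R_0(z)\|_{L^s\to L^t}\le C|z|^{\frac d2(\frac1s-\frac1t)-1},\qquad z\in\C\setminus[0,\infty),
\end{equation}
provided that $1<s,t<\infty$ and
\begin{equation}\label{range}
\frac2{d+1}\le\frac1s-\frac1t\le\frac2d,\qquad \frac1s>\frac{d+1}{2d},\qquad \frac1t<\frac{d-1}{2d}.
\end{equation}

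\begin{lemma}\label{lemholder}
Let $d\ge2$, $s>1$ and $\frac1{d+1}<\frac1s-\frac12\le\frac1d$. For every compact interval $I\subset(0,\infty)$, the map $z\mapsto R_0(z)$ is H\"older continuous on $I+\I(0,1]$ in the norm of operators from $L^s$ to $L^{s'}$.
\end{lemma}

\begin{proof}
Let $\beta\in C_0^\infty(0,\infty)$ equal $1$ near $I$. The operator $(1-\beta)(H_0)R_0(z)$ is Lipschitz in $z$ as a map $W^{-1,2}\to W^{1,2}$, and hence as a map $L^s\to L^{s'}$ by Sobolev embedding. The convolution kernel of $\beta(H_0)R_0(z)$ is
$$\int_0^\infty\frac{n_x(t)}{t-z}\,\rd t,\qquad n_x(t):=C\beta(t)t^{\frac d2-1}\int_{|\xi|=1}\e^{\I\sqrt t\,x\cdot\xi}\,\rd S(\xi).$$
Stationary phase gives $|n_x|\le C\jx^{-1/2}$ and $|n_x'|\le C\jx^{1/2}$. So $n_x$ is bounded in $C^{1/2}$, uniformly in $x$. By the Plemelj--Privalov theorem, the same holds for its Cauchy integral in the upper half-plane. Thus $\beta(H_0)(R_0(z)-R_0(z'))$ is $\mathcal O(|z-z'|^{1/2})$ from $L^1$ to $L^\infty$. By \eqref{sobolev} it is $\mathcal O(1)$ from $L^{s_0}$ to $L^{s_0'}$, where $\frac1{s_0}=\frac12+\frac1{d+1}$. Since $1<s<s_0$, interpolation proves the claim.
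\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thmshort}}]
In case (b), the operator $\jx^{-\tau/2}R_0(z)\jx^{-\tau/2}$ is H\"older continuous up to compact subsets of $(0,\infty)$ by the limiting absorption principle; see \cite{Y}. So Lemmas~\ref{lemzeros} and \ref{lemenv} give the claim.

In case (a), let $\frac1{s_1}:=\frac12+\frac1{2p}$. If $p<\frac{d+1}2$, put $s:=s_1$. If $p=\frac{d+1}2$, take $s$ slightly smaller than $s_1$. Define $t$ by $\frac1s-\frac1t=\frac1p$. Then $s$ satisfies the assumption of Lemma~\ref{lemholder}, and both $(s,t)$ and $(s_1,s_1')$ satisfy \eqref{range}.

Fix a compact interval $I\subset(0,\infty)$. Write $V=V_0+V_1$, where $V_0$ is bounded and supported in a ball with characteristic function $\chi$, and $\|V_1\|_p$ is small. By \eqref{sobolev} and H\"older's inequality, we may assume that $V_1R_0(z)$ has norm at most $\frac12$ on both $L^s$ and $L^{s_1}$ for all $z\notin[0,\infty)$ with $|z|\ge\min I$. Such $z$ lie in the resolvent set of $H_{V_1}$, and
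$$R_{V_1}(z)\chi=R_0(z)T(z),\qquad T(z):=(1+V_1R_0(z))^{-1}\chi,$$
where $T(z):L^2\to L^s\cap L^{s_1}$ is uniformly bounded. Moreover, $z\in\sd(H_V)$ if and only if $-1$ is an eigenvalue of the compact operator $S(z):=V_0R_{V_1}(z)\chi$.

There is $t_1$ such that $(s_1,t_1)$ satisfies \eqref{range} with $\frac1{s_1}-\frac1{t_1}<\frac2d$. Since $t_1>2$, we get $\|S(z)\|\le C\|R_0(z)\|_{L^{s_1}\to L^{t_1}}\to0$ as $|z|\to\infty$. So $\sd(H_V)$ is bounded.

For $f,g\in L^2$, the resolvent identity and transposition give
$$\int g\,\chi\big(R_{V_1}(z)-R_{V_1}(z')\big)\chi f=\int\big(T(z)g\big)\,\big(R_0(z)-R_0(z')\big)T(z')f.$$
Both $T(z)g$ and $T(z')f$ are controlled in $L^s$. Hence Lemma~\ref{lemholder} shows that $S$ is H\"older continuous on $I+\I(0,1]$. As $I$ was arbitrary, Lemma~\ref{lemzeros} and compactness yield \eqref{BC}.
\end{proof}

\section{Schr\"odinger operator with Schwartz potential}\label{secschwartz}

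Let $Z$ be as in Theorem~\ref{thmschwartz}. We may assume that it is infinite, and write $Z=\{k_n^2:n\in\N\}$ with distinct $k_n$ in the first quadrant. The accumulation points of $(k_n)$ form a compact set $X\subset(0,\infty)$. Let $\delta(t):=\inf_n|t-k_n|$ for $t\in\R$. By \eqref{BC}, $\sum_n\im k_n<\infty$ and $\log_+(1/\delta)$ is integrable. In particular, $X=\{\delta=0\}$ has measure zero.

Fix a compact interval $I\subset(0,\infty)$ with $X$ in its interior. Fix a smooth convex Jordan curve $\Gamma\subset\{\re k>0,\ \im k\le0\}$ with $\Gamma\cap\R=I$, oriented clockwise. Finally, fix a bounded convex domain $\cU\supset\Gamma$ whose closure lies in $\{\re k>0\}$.

The first lemma adapts the construction of Taylor and Williams \cite{TW}.

\begin{lemma}\label{lemG}
For every $\eps>0$ there are $N\in\N$ and a complex measure $\mu_0$ on $\Gamma$, with $C^\infty$ density and total variation at most $\eps$, such that the zeros of
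$$G(k):=1+\int_\Gamma\frac{\rd\mu_0(\zeta)}{\zeta-k},\qquad \im k>0,$$
are exactly the points $k_n$, $n\ge N$.
\end{lemma}

\begin{proof}
Let $\widetilde\delta$ be a regularised distance \cite[Chapter~VI, Theorem~2]{St}: it is comparable to $\delta$, smooth on $\R\setminus X$, and $|\widetilde\delta^{(j)}|\le C_j\delta^{1-j}$. The measures $e_m$ of the sets $\{\widetilde\delta\le2^{1-m}\}$ are summable. Choose $0\le\gamma_m\le m$ with $\gamma_m\to\infty$ and $\sum_m\gamma_me_m<\infty$. Let $\xi\in C_0^\infty(-2,2)$ with $0\le\xi\le1$ and $\xi=1$ on $[0,1]$. Define
$$\phi_N:=\sum_{m\ge N}\gamma_m\,\xi(2^m\widetilde\delta),\qquad G(k):=\exp\Big(\frac\I\pi\int_\R\frac{\phi_N(t)}{t-k}\,\rd t\Big)\prod_{n\ge N}\frac{k-k_n}{k-\overline{k_n}}.$$
For large $N$, the support of $\phi_N$ lies in the interior of $I$ and the poles lie inside $\Gamma$. Then $G$ is holomorphic and bounded outside $\Gamma$, and $G(\infty)=1$. In the upper half-plane it satisfies $|G|\le1$ and has the required zeros. Its boundary values on $I\setminus X$ are smooth and have modulus $\e^{-\phi_N}$.

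On $I\setminus X$ we have $|\phi_N^{(j)}|\le C_j\delta^{-j-1}$. The same bounds hold for the boundary values of the Cauchy integral of $\phi_N$; to see this at a point $t$, split $\phi_N$ with a smooth cutoff to the interval of length $\delta(t)$ centred at $t$. The logarithmic derivative of the product is
$$\sum_{n\ge N}\frac{2\I\im k_n}{(t-k_n)(t-\overline{k_n})},$$
and its $j$-th derivative is $\mathcal O(\delta^{-j-2})$. So every derivative of $G$ on $I\setminus X$ is bounded by a constant times $\e^{-\phi_N}$ times a power of $1/\delta$. Now $\phi_N/\log(1/\delta)\to\infty$ as $\delta\to0$, and $\delta\le\dist(\cdot,X)$. Therefore $G$, extended by $0$ on $X$, is $C^\infty$ on $\Gamma$.

Cauchy's formula gives the representation with $\rd\mu_0:=(2\pi\I)^{-1}(G-1)\,\rd\zeta$. As $N\to\infty$, we have $\|\phi_N\|_1\to0$ and $\supp\phi_N$ shrinks to $X$. Hence $G\to1$ boundedly on $\Gamma\setminus X$, and the total variation of $\mu_0$ tends to $0$.
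\end{proof}

Next we use a Marchenko equation, in the spectral form of Fokas and Ablowitz \cite{FA}. For a solution $h$ of \eqref{free}, put
$$D_h(r,\zeta):=\frac{[h_-(\cdot,\zeta),h](r)}{\zeta^2-k^2},\qquad\text{so that}\qquad \partial_rD_h=h_-(r,\zeta)h(r).$$
For $h=h_-(\cdot,k)$ the singularity at $\zeta=k$ is removable. Given $A\in H^\infty(\cU)$ with $\|A\|<2$, we set $\mu:=A\mu_0$ and consider, for $r\ge\frac12$ and $\re k>0$,
\begin{align}
\psi(r,k)&=h_-(r,k)+\int_\Gamma D_{h_-(\cdot,k)}(r,\zeta)\,\psi(r,\zeta)\,\rd\mu(\zeta),\label{marchenko}\\
f(r,k)&:=h_+(r,k)+\int_\Gamma D_{h_+(\cdot,k)}(r,\zeta)\,\psi(r,\zeta)\,\rd\mu(\zeta),\qquad k\notin\Gamma,\label{jost}\\
W(r)&:=2P'(r),\qquad P(r):=\int_\Gamma h_-(r,\zeta)\,\psi(r,\zeta)\,\rd\mu(\zeta).\notag
\end{align}
The constants in the $\mathcal O(\eps)$ terms below depend only on $d$, $\Gamma$ and $\cU$.

\begin{lemma}\label{lemdress}
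For small $\eps$, equation \eqref{marchenko} has a unique solution $\psi$, which is holomorphic in $k$ and in $A$. Moreover:
\begin{enumerate}
\item[\rm i)] $W$ and all its derivatives decay faster than any power of $r$, and $W$ is holomorphic in $A$ in each norm $\sup_r r^n|W(r)|$;
\item[\rm ii)] $\|W\|_\infty=\mathcal O(\eps)$, and at $r=1$ both $\psi-h_-$ and its $r$-derivative are $\mathcal O(\eps)$ on $\cU$;
\item[\rm iii)] $\psi$ and $f$ solve $-y''+(q+W)y=k^2y$, and $\e^{\I kr}\psi\to1$, $\e^{-\I kr}f\to1$ as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel in \eqref{marchenko} equals $\e^{-\I(k+\zeta)r}c_r(k,\zeta)$, where $c_r$ is holomorphic for $\re k,\re\zeta>0$. By the Hankel asymptotics and Cauchy's estimates, $c_r$ and its $r$-derivatives are locally bounded in $(k,\zeta)$, uniformly in $r\ge\frac12$. For $\widetilde\psi:=\e^{\I kr}\psi$ the equation reads
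$$\widetilde\psi(r,k)=\e^{\I kr}h_-(r,k)+\int_\Gamma c_r(k,\zeta)\e^{-2\I\zeta r}\widetilde\psi(r,\zeta)\,\rd\mu(\zeta).$$
Since $|\e^{-2\I\zeta r}|\le1$ on $\Gamma$, the integral operator has norm $\mathcal O(\eps)$ on $C(\Gamma)$. We solve the equation there by a Neumann series, and it then defines $\widetilde\psi$ for all $k$. The solution is holomorphic in $k$ and $A$. Differentiating the equation shows that all its $r$-derivatives are locally bounded in $k$, uniformly in $r$ and $A$. This gives ii).

Each derivative of $P$ has the form $\int_\Gamma\e^{-2\I\zeta r}a(r,\zeta)\,\rd\mu_0(\zeta)$, where $a(r,\cdot)$ is holomorphic and uniformly bounded in a fixed neighbourhood of $\Gamma$. So do $\e^{\I kr}(\psi-h_-)$ and $\e^{-\I kr}(f-h_+)$ for fixed $k$. As $\mu_0$ has a smooth density, integration by parts along the closed curve $\Gamma$ shows that these integrals are $\mathcal O(r^{-n})$ for every $n$, uniformly in $A$. This proves i) and the asymptotics in iii).

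Let $h$ be one of $h_\pm(\cdot,k)$, and let $y:=h+\int D_h\psi\,\rd\mu$. Inside integrals, $h_-$ and $\psi$ are evaluated at $(r,\zeta)$. Then
$$y''=h''+(Ph)'+h\int h_-\psi'\,\rd\mu+\int D_h\psi''\,\rd\mu,$$
$$\int(\zeta^2-k^2)D_h\psi\,\rd\mu=Ph'-h\int h_-'\psi\,\rd\mu.$$
With $\mathcal R(r,\zeta):=-\psi''+(q+W-\zeta^2)\psi$, it follows that
$$-y''+(q+W-k^2)y=(W-2P')h+\int D_h\mathcal R\,\rd\mu=\int D_h\mathcal R\,\rd\mu.$$
For $h=h_-(\cdot,k)$ this says that $\mathcal R$ solves the homogeneous version of \eqref{marchenko}. So $\mathcal R=0$. The choice $h=h_+(\cdot,k)$ then gives the equation for $f$.
\end{proof}

Fix a smooth function $\chi_0$ with values in $[0,1]$ that vanishes for $r\le\frac12$ and equals $1$ for $r\ge1$. Our potential will be
$$V(x):=Q(r)+\chi_0(r)W(r),\qquad \supp Q\subset[\tfrac18,\tfrac14],\quad \|Q\|_\infty<\eps.$$
Spherical harmonics of degree $\ell$ reduce $H_Vu=k^2u$ to
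$$-y''+\Big(\frac{(\nu+\ell)^2-\frac14}{r^2}+V\Big)y=k^2y.$$
For $d=1$ there are only the channels $\ell=0,1$ of even and odd functions. Let $\varphi_\ell(r,k)$ be the solution that equals $r^{1/2}k^{-\nu-\ell}J_{\nu+\ell}(kr)$ near $r=0$; it is entire in $k$. For $\im k>0$, the number $k^2$ is an eigenvalue in channel $\ell$ if and only if $\varphi_\ell$ is proportional to the solution that decays at infinity.

\begin{lemma}\label{lemfixed}
For small $\eps$ one can choose $A=A(Q)$, holomorphic in $Q\in L^\infty(\frac18,\frac14)$ with $\|Q\|_\infty<\eps$, such that the following holds. For $k\in\cU$ with $\im k>0$, the number $k^2$ is an eigenvalue in channel $0$ if and only if $G(k)=0$. The other eigenvalues in this channel have no accumulation point in $(0,\infty)$.
\end{lemma}

\begin{proof}
Put $Y(r,k,\zeta):=(\zeta+k)^{-1}[h_-(\cdot,\zeta),h_+(\cdot,k)](r)\,\psi(r,\zeta)A(\zeta)$, and note that $Y(r,k,k)=\I\psi(r,k)A(k)$. For $k\in\cU$ with $\im k>0$, formula \eqref{jost} becomes
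\begin{equation}\label{split}
f=h_++e+\I A(G-1)\psi,\qquad e(r,k):=\int_\Gamma\frac{Y(r,k,\zeta)-Y(r,k,k)}{\zeta-k}\,\rd\mu_0(\zeta).
\end{equation}
The function $e$ is holomorphic on all of $\cU$. Since $\Gamma$ is a compact subset of $\cU$, the difference quotient is bounded by $C\sup_{\cU}|Y(r,k,\cdot)|$, and likewise for $\partial_rY$. So $e$ and $\partial_re$ are $\mathcal O(\eps)$ at $r=1$. Taking all Wronskians at $r=1$, we define
$$\cT(A,Q):=\frac{[\varphi_0,h_++e]}{\I[\varphi_0,\psi]}.$$

For the zero potential, $\varphi_0$ equals $\e^{-\I(d-1)\pi/4}h_++\e^{\I(d-1)\pi/4}h_-$ times a factor that has no zeros on $\overline\cU$. In that case $[\varphi_0,h_-]$ has no zeros on $\overline\cU$, and $[\varphi_0,h_+]/(\I[\varphi_0,h_-])$ is a constant $A_0$ of modulus $1$. By Lemma~\ref{lemdress}~ii), all Cauchy data at $r=1$ differ from the free ones by $\mathcal O(\eps)$. So $[\varphi_0,\psi]$ is bounded away from $0$ on $\cU$, and $\cT$ is a holomorphic map into $H^\infty(\cU)$ with
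$$\|\cT(A,Q)-A_0\|=\mathcal O(\eps),\qquad \|A-A_0\|<1,\quad \|Q\|_\infty<\eps.$$
By Cauchy's estimate, $\cT(\cdot,Q)$ is a contraction of the ball $\|A-A_0\|\le\frac12$ with constant $\mathcal O(\eps)$. Its fixed point $A(Q)$ is holomorphic in $Q$. For this choice, \eqref{split} gives
$$[\varphi_0,f]=\I A\,[\varphi_0,\psi]\,G.$$
The factor in front of $G$ has no zeros, which proves the first claim.

Near a point of $(0,\infty)\setminus\cU$, the eigenvalues are given by the zeros of $[\varphi_0,f]$ in $\im k>0$. Near a point of $(-\infty,0)$ they are given by those of $[\varphi_0(\cdot,k),\psi(\cdot,-k)]$. Both functions are holomorphic across the real axis there. They do not vanish identically because $\sd(H_V)$ is countable. This proves the second claim.
\end{proof}

From now on $A=A(Q)$. Let $\cQ$ be the set of $Q\in C^\infty(\R)$ with $\supp Q\subset[\frac18,\frac14]$ and $\|Q\|_\infty<\eps$. It is an open convex subset of a Fr\'echet space. Let $f_\ell(r,k)\sim\e^{\I kr}$ be the Jost solution in channel $\ell$, and put $F_\ell(k,Q):=[\varphi_\ell,f_\ell]$. By the usual Volterra equation and Lemma~\ref{lemdress}~i), $F_\ell$ is continuous for $k\in\K$, continuously differentiable for real $k\ne0$, and holomorphic in $Q$.

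\begin{lemma}\label{lemchannels}
There is $Q\in\cQ$ such that $F_\ell(k,Q)\ne0$ for all $\ell\ge1$ and $k\in\R\setminus\{0\}$.
\end{lemma}

\begin{proof}
Fix $\ell\ge1$ and $k_*\in\R\setminus\{0\}$, and put $\lm:=k_*^2$. We first show that $F_\ell(k_*,\cdot)$ does not vanish identically on $\cQ$. Suppose that it does. We differentiate at $0$ in the direction $Q$ and denote this derivative by a dot. We have $\dot F_\ell=-\int\dot V\varphi_\ell f_\ell\,\rd r$, and $f_\ell(\cdot,k_*)$ is a non-zero multiple of the bounded function $\varphi_\ell(\cdot,k_*)$. Thus $\int(Q+\chi_0\dot W)\varphi_\ell^2\,\rd r=0$. Moreover,
$$\|\dot W\|_{L^1}\le C\|\dot A\|,\qquad \dot A=(1-\partial_A\cT)^{-1}(\partial_Q\cT)Q.$$
For fixed $A$, the function $\cT$ depends on $Q$ only through the Cauchy data of $\varphi_0$ at $r=1$, and it is homogeneous of degree $0$ in these. Hence $(\partial_Q\cT)Q$ is a bounded multiple of $[\varphi_0,(\partial_Q\varphi_0)Q](1)=\int Q\varphi_0^2\,\rd r$. We conclude that
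$$\Big|\int Q(r)\varphi_\ell(r,k_*)^2\,\rd r\Big|\le C\sup_{k\in\cU}\Big|\int Q(r)\varphi_0(r,k)^2\,\rd r\Big|$$
for all smooth $Q$ supported in $[\frac18,\frac14]$. By the Hahn--Banach theorem there is a complex measure $m$ on $\{k^2:k\in\overline\cU\}$ with
\begin{equation}\label{repr}
\varphi_\ell(r,k_*)^2=\int\varphi_0(r,\sqrt z)^2\,\rd m(z),\qquad \tfrac18\le r\le\tfrac14.
\end{equation}
The potential belonging to $Q=0$ vanishes for $r\le\frac12$, so \eqref{repr} involves only the free Bessel solutions. Both sides are $r^{d-1}$ times an entire function of $r$, and we may compare Taylor coefficients.

Let $d\ge2$. By \cite[Equation~9.1.14]{AS}, the coefficient of $x^{2n+2\nu}$ in $J_{\nu+\ell}(x)^2$ is zero for $n<\ell$. For $n\ge\ell$ it is $(-1)^{n-\ell}/((n-\ell)!\,(n+\ell+d-2)!)$ times a positive number independent of $\ell$. Hence, after multiplying $m$ by a constant,
$$\int z^n\,\rd m(z)=\lm^n\prod_{j=0}^{\ell-1}\frac{n-j}{n+d-1+j},\qquad n\ge0.$$
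Therefore every polynomial $g$ satisfies
$$\int\prod_{j=0}^{\ell-1}(z\partial_z+d-1+j)\,g\;\rd m=\Big(\prod_{j=0}^{\ell-1}(z\partial_z-j)\,g\Big)(\lm).$$
By Runge's theorem this extends to all $g$ holomorphic in $\C\setminus(-\infty,0]$, a domain that contains $\lm$ and $\supp m$. For $g(z)=z^{1-d}$ the left side vanishes and the right side does not, a contradiction.

For $d=\ell=1$, equation \eqref{repr} reads $\lm^{-1}\sin^2(k_*r)=\int\cos^2(\sqrt z\,r)\,\rd m$. It gives $\int\rd m=0$ and $\int zg\,\rd m=-g(\lm)$ for polynomials $g$. Now $g(z)=1/z$ yields the contradiction.

For each $\ell\ge1$ we can therefore cover $\R\setminus\{0\}$ by countably many compact intervals $I_j$ such that $F_\ell(\cdot,Q_j)$ has no zeros near $I_j$ for some $Q_j\in\cQ$. The set of $Q\in\cQ$ for which $F_\ell(\cdot,Q)$ has no zeros on $I_j$ is open. It is also dense, by Lemma~\ref{lemgeneric} applied on the complex line through $Q_j$ and any given element of $\cQ$. Baire's theorem completes the proof.
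\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thmschwartz}}]
Take $Q$ from Lemma~\ref{lemchannels}. By Lemma~\ref{lemdress}, $V=Q+\chi_0W$ is a radial Schwartz function, and $\|V\|_\infty\le\cE$ for small $\eps$. By Lemmas~\ref{lemG} and \ref{lemfixed}, all but finitely many points of $Z$ are eigenvalues in channel $0$, and the remaining eigenvalues in this channel do not accumulate in $(0,\infty)$.

By Lemma~\ref{lemchannels}, the eigenvalues in any single channel $\ell\ge1$ do not accumulate in $(0,\infty)$ either. The compact operators $S(k^2)$ of Lemma~\ref{lemenv} commute with the projections $\Pi_\ell$ onto the channels, and $\Pi_\ell\to0$ strongly. Hence $\|S(k^2)\Pi_\ell\|\to0$ uniformly on compact subsets of $\K$. So only finitely many channels contribute eigenvalues $k^2$ with $k$ in such a set. It follows that $\sd(H_V)\setminus Z$ has no non-zero accumulation point. Since it is bounded by Lemma~\ref{lemenv}, it is finite outside any neighbourhood of $0$.
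\end{proof}

\end{document}
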